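\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newcommand{\Zp}{\mathbf{Z}_p}
\newcommand{\Fp}{\mathbf{F}_p}
\newcommand{\uZ}{\underline{\mathbf{Z}}_p}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}

\begin{document}

\title[Finite groups suffice]{Finite groups suffice: resolving the $K(n)$-local sphere and detecting the stable stems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every prime $p$ and every height $n$ the $K(n)$-local sphere has a finite resolution by summands of finite wedges of higher real $K$-theories. Its length is $n^2$, which is the least possible.

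We also show that every 2-primary element in the stable homotopy groups of spheres is detected in the fixed points of the norm $N_{C_2}^GMU_{\mathbf R}$ of Real bordism for some finite 2-group $G$. Any $G$ of large enough rank will do, although cyclic groups are known to be insufficient.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec-intro}

In \cite{HHR} Hill, Hopkins and Ravenel studied the Kervaire invariant elements by mapping the sphere to the fixed points of a localization of
\[
MU^{((G))}=N_{C_2}^GMU_{\mathbf R}
\]
for $G=C_8$. In \cite{HHRC4} they computed the slice spectral sequence of a smaller analog $K_{[2]}$ for $G=C_4$, and found that it detects $\nu$, $\epsilon$, $\kappa$ and $\overline\kappa$. Such computations are laborious, and one would like to know how far they can lead. {\em The purpose of this paper is to show that fixed points of finite groups account for the whole sphere.} This statement has a periodic form and a connective form.

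We begin with the periodic one. Let $E$ be the Lubin--Tate spectrum of the height $n$ Honda formal group over $\mathbf F_{p^n}$. It is acted on by the Morava stabilizer group $\GG=\mathbb S\rtimes\operatorname{Gal}(\mathbf F_{p^n}/\Fp)$, and $E^{h\GG}=L_{K(n)}S^0$. The spectra $E^{hF}$ for finite $F\subset\GG$ are the {\em higher real $K$-theories}. For cyclic 2-groups they are modeled by spectra such as $K_{[2]}$; see \cite{BHSZ}. Write $K_*$ for homology with coefficients in the 2-periodic Morava $K$-theory $E/\mathfrak m$.

\begin{defin}\label{def-res}
A {\bf resolution of length $L$} of a $K(n)$-local spectrum $Y$ is a tower
\[
Y\simeq Y_L\to Y_{L-1}\to\dots\to Y_0=I_0
\]
with fiber sequences $\Sigma^{-i}I_i\to Y_i\to Y_{i-1}$, such that each $I_i$ is a retract of a finite wedge of higher real $K$-theories and the resulting sequence
\[
0\to K_*Y\to K_*I_0\to K_*I_1\to\dots\to K_*I_L\to0
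\]
is exact.
\end{defin}

The model is the fiber sequence $L_{K(1)}S^0\to KO^\wedge_2\to KO^\wedge_2$. Goerss, Henn, Mahowald and Rezk \cite{GHMR} found a resolution of length 4 for $n=2$ and $p=3$. Henn \cite{Henn} built algebraic resolutions at odd primes and took up the problem of realizing them, which he did for $n=p-1$ and for $n$ not divisible by $p-1$. For further work at height 2 see \cite{Behrens,Beaudry,BG,Henn2}. Symonds \cite{Symonds} constructed algebraic resolutions by permutation modules for general profinite groups of finite virtual cohomological dimension.

These results are a main reason for computing higher real $K$-theories; see the introduction of \cite{DHL}. To our knowledge no topological resolution was known at a general height divisible by $p-1$. For $p=2$ that is every height above two.

\begin{thm}\label{thm-res}
{\bf The Resolution Theorem.} Let $p$ be any prime and $n\geq1$.
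\begin{enumerate}
\item[(i)] $L_{K(n)}S^0$ has a resolution of length $n^2$, and none shorter.
\item[(ii)] For every closed subgroup $G\subseteq\GG$, the spectrum $E^{hG}$ has a resolution of length at most
\[
\max_F\bigl(\dim C_G(F)+\log_p|F|\bigr),
\]
where $F$ runs over the finite $p$-subgroups of $G$.
\end{enumerate}
Only the spectra $E^{hF}$ for finite $p$-subgroups $F$ are needed. If $G$ in (ii) is a pro-$p$ group, the terms can be taken to be finite wedges of these.
\end{thm}

Smashing the tower with a spectrum $X$ gives a spectral sequence with $n^2+1$ columns that converges to $\pi_*L_{K(n)}X$. Its $E_1$-term consists of summands of the completed higher real $K$-homology of $X$.

Now we turn to the connective form. Li, Shi, Wang and Xu \cite{LSWX} showed that $MU^{((G))}$, for $G$ a cyclic 2-group, detects the Hopf and Kervaire classes and the $\overline\kappa$-family when these exist. However Hill \cite{Hill} showed that $\eta^3$ is detected for no cyclic $G$. {\em This failure disappears once $G$ is allowed to have large rank.}

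For a finite group $V$ and a spectrum $X$, let $X^{\wedge V}$ be the smash power indexed by $V$, with $V$ acting by translation. Put
\[
r(p,k)=(k+1)(2k+1)\bigl(1+\lfloor\log_p2k\rfloor\bigr).
\]

\begin{thm}\label{thm-det}
{\bf The Universal Detection Theorem.} Let $k\geq1$.
\begin{enumerate}
\item[(i)] If $V$ is an elementary abelian $p$-group of rank at least $r(p,k)$, then the Hurewicz map
\[
\pi_iS^0_{(p)}\to\pi_i\bigl(H\Fp^{\wedge V}\bigr)^{hV}
\]
is split injective for $0<i\leq k$. It carries each nonzero element to one whose filtration in the homotopy fixed point spectral sequence is the Adams filtration of the original.
\item[(ii)] Let $G$ be a finite 2-group with a central subgroup $C_2$, containing an elementary abelian subgroup of rank greater than $r(2,k)$. Then $\pi_iS^0_{(2)}\to\pi_i^GMU^{((G))}_{(2)}$ is split injective for $0<i\leq k$.
\end{enumerate}
\end{thm}

{\em The reader should not expect small answers.} We do not list the terms of the resolution, which can be numerous, and the bound $r(p,k)$ is crude.

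\bigskip

The paper is organized as follows. The next five sections prove the Resolution Theorem. The last one, which is independent of them, proves the Universal Detection Theorem.

In \S\ref{sec-rec} we recall what we need about $E$ and about $p$-adic Lie groups.

In \S\ref{sec-fin} we give a criterion for a complex of Iwasawa modules to have finite projective dimension. It uses Serre's tensor induction \cite{Serre}.

In \S\ref{sec-chain} we build a finite complex of permutation modules that is exact on the fixed points of every finite $p$-subgroup. Complexes of this kind go back to \cite{Symonds}, and building them one isotropy type at a time is familiar for discrete groups \cite{Lueck}. We give a proof because we need this particular form and a bound on its length.

In \S\ref{sec-lift} we realize the complex by spectra. The realizations in \cite{GHMR,Henn,BG} use obstruction theory in the $K(n)$-local category, which requires knowledge of the groups $\pi_*E^{hF}$. We lift instead to a category of pro-spectra in which the relevant mapping spectra are connective. There the obstructions vanish by an argument of Wall \cite{Wall}. The spectrum $E$ enters only afterwards.

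In \S\ref{sec-length} we show that the length is $n^2$.

In \S\ref{sec-det} we treat the Hurewicz image. The point is that each time the group is enlarged by a direct factor, a double coset formula removes one layer of a finite filtration.

\section{Recollections about Lubin--Tate theory and $p$-adic Lie groups}\label{sec-rec}

We use the following results of Devinatz and Hopkins \cite{DH}. There is a contravariant functor $\GG/U\mapsto E^{hU}$ from finite continuous $\GG$-orbits to $K(n)$-local commutative ring spectra, with $E^{h\GG}=L_{K(n)}S^0$. It extends to orbits $\GG/H$, for $H$ closed, by the $K(n)$-local colimit of the $E^{hU}$ over open $U\supseteq H$. For finite $H$ this is the usual homotopy fixed point spectrum.

The Morava module $\pi_*L_{K(n)}(E\wedge E^{hH})$ is the module of continuous functions $\Map^c(\GG/H,E_*)$, naturally in the orbit. It is pro-free, so by \cite[\S8]{HS} we get
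\begin{equation}\label{eq-K}
K_*E^{hH}\cong\Map^c(\GG/H,K_*),\qquad K_*=\mathbf F_{p^n}[u^{\pm1}].
\end{equation}

Let $\mathbb D$ be the central division algebra over $\mathbf Q_p$ with invariant $1/n$. Then $\mathbb S$ is the group of units in its maximal order, and $\GG\cong\mathbb D^\times/p^{\mathbf Z}$. Thus $\GG$ is a compact $p$-adic Lie group of dimension $n^2$ with Lie algebra $\mathbb D$.

Closed subgroups and Hausdorff quotients of compact $p$-adic Lie groups are again such groups. For any such group $\Gamma$, of dimension $e$, we have the following; see \cite{Lazard,DDMS}.
\begin{itemize}
\item $\Gamma$ has arbitrarily small open normal torsion free pro-$p$ subgroups $U$. Each has cohomological dimension $e$, with $H^e(U;\Fp)\neq0$, and $\Zp$ has projective dimension $e$ over $\Zp[[U]]$.
\item The ring $\Zp[[\Gamma]]$ is Noetherian and semiperfect. It is local if $\Gamma$ is pro-$p$.
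\item $\Gamma$ has finitely many conjugacy classes of finite $p$-subgroups.
\end{itemize}

For a profinite set $T=\lim T_i$ we write $\Zp[[T]]=\lim\Zp[T_i]$, and $C(T)$ for the ring of locally constant $\Fp$-valued functions on $T$. For a compact $\Zp$-module $M$ we write $M^\vee=\Hom^c(M,\Fp)$. This functor preserves quasi-isomorphisms between bounded complexes of torsion free compact modules. Cohomology of profinite groups is always continuous.

\section{A criterion for finite projective dimension}\label{sec-fin}

In this section $W$ is a compact $p$-adic Lie group of dimension $e$, and $U$ is an open normal torsion free pro-$p$ subgroup.

\begin{lem}\label{lem-serre}
{\bf Finite subgroups control high cohomology.} Let $Y$ be a bounded cochain complex of discrete $\Fp[W]$-modules. Suppose that for every finite $p$-subgroup $B\subseteq W$, the restriction of $Y$ to $B$ is quasi-isomorphic to a bounded complex of free $\Fp[B]$-modules in degrees at most $m$. Then for every discrete $\Fp[W]$-module $M$,
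\[
H^i(W;Y\otimes M)=0\qquad\mbox{for }i>m+e|W/U|.
\]
\end{lem}

\begin{proof}
Over $U$ the module $\Fp$ has an injective resolution $I^0\to\dots\to I^e$. Since $U$ is pro-$p$, each $I^j$ is a sum of copies of $C(U)$, and hence an equivariant module over the ring $C(U)$.

Tensor induction from $U$ to $W$ turns $I^\bullet$ into a resolution $J^\bullet$ of $\Fp$ by discrete $W$-modules, of length $e|W/U|$. Each $J^j$ is a $W$-equivariant module over $C(T)$, where $T\cong U^{W/U}$ is the $W$-space coinduced from $U$. The group $U$ acts freely on $T$, so every stabilizer $W_t$ is finite.

It suffices to show that $H^i(W;J^j\otimes Y\otimes M)=0$ for $i>m$. This group is a module over $C(T/W)$, so it vanishes if its stalks do. Cohomology commutes with filtered colimits, so Shapiro's lemma identifies the stalk at the orbit of $t$ with
\[
H^i(W_t;J^j_t\otimes Y\otimes M).
\]
This injects into the corresponding group for a Sylow $p$-subgroup $B$ of $W_t$. The tensor product of a free $\Fp[B]$-module with any module is free, so that group is zero for $i>m$.
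\end{proof}

\begin{prop}\label{prop-perfect}
{\bf A bound on projective dimension.} Let $D$ be a chain complex of finitely generated $\Zp[[W]]$-modules in degrees $0$ through $m$. Suppose that $D_0=\Zp$, that $D_i$ is projective over $\Zp[[U]]$ for $i>0$, and that $D^\vee$ satisfies the hypothesis of Lemma \ref{lem-serre}. Then there is a quasi-isomorphism $Q\to D$, where $Q$ is a complex of finitely generated projective $\Zp[[W]]$-modules in degrees $0$ through $\max(e,m)$.
\end{prop}

\begin{proof}
Put $m'=\max(e,m)$. Choose a quasi-isomorphism $Q'\to D$ from a nonnegative complex of finitely generated projectives, and let $N$ be the cokernel of $Q'_{m'+1}\to Q'_{m'}$. We will show that $N$ is projective. Then we can take $Q$ to be the truncation of $Q'$ with $N$ in degree $m'$.

For $i>0$ we have $\Ext^i(N,-)=\Ext^{i+m'}(D,-)$. Over $\Zp[[U]]$ the complex $D$ has projective dimension at most $m'$, so $N$ is projective over $\Zp[[U]]$.

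For each of the finitely many simple $\Zp[[W]]$-modules $M$,
\[
\Ext^i_{\Zp[[W]]}(D,M)=H^i(W;D^\vee\otimes M)
\]
vanishes for large $i$ by Lemma \ref{lem-serre}. Hence the minimal projective resolution of $N$ has finite length, say $c$. This implies that $\Ext^c_{\Zp[[W]]}(N,\Zp[[W]])\neq0$. Since $\Zp[[W]]$ is coinduced from $U$, this group equals $\Ext^c_{\Zp[[U]]}(N,\Zp[[U]])$. Therefore $c=0$.
\end{proof}

\section{Some chain complexes of coefficient systems}\label{sec-chain}

Let $\Gamma$ be a compact $p$-adic Lie group. For a finite $p$-subgroup $A$ let $W_A=N_\Gamma(A)/A$. It has the same dimension as the centralizer of $A$.

\begin{defin}\label{def-coeff}
{\bf Coefficient systems.} Let $\mathcal O$ be the $\Zp$-linear category whose objects are the finite $p$-subgroups of $\Gamma$, with
\[
\mathcal O(A,A')=\Zp[[(\Gamma/A')^A]].
\]
Composition is the continuous bilinear extension of composition of maps of orbits. A {\em coefficient system} is a contravariant linear functor from $\mathcal O$ to $\Zp$-modules. The constant one is denoted by $\uZ$, and the one represented by $A$ is denoted by $P_A$.

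A {\em projective of type $A$} is a retract of a finite sum of copies of $P_A$. A {\em finite projective} is a finite sum of projectives of various types.
\end{defin}

The value $M(A)$ of a coefficient system is a $\Zp[[W_A]]$-module. Evaluation at $A$ has a left adjoint $\Lambda_A$, given by tensoring with $P_A$ over $\Zp[[W_A]]$. It takes finitely generated projective modules to projectives of type $A$. We have $(\Lambda_AQ)(A)=Q$, and $(\Lambda_AQ)(A')=0$ unless $A'$ is conjugate to a subgroup of $A$.

\begin{lem}\label{lem-orbits}
{\bf Fixed points of orbits.} The set $(\Gamma/A')^A$ is a finite union of $W_A$-orbits with finite stabilizers. Hence for a finite projective $P$, the module $P(A)$ is finitely generated over $\Zp[[W_A]]$, and is projective over $\Zp[[U]]$ for any open torsion free $U\subseteq W_A$.
\end{lem}

\begin{proof}
The coset $gA'$ is fixed by $A$ iff $g^{-1}Ag\subseteq A'$. Two such cosets are in the same $N_\Gamma(A)$-orbit iff these subgroups of $A'$ are conjugate in $A'$, so there are finitely many orbits. The stabilizers are subquotients of conjugates of $A'$.
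\end{proof}

\begin{lem}\label{lem-sing}
{\bf Removing the singular part.} Let $A\subsetneq B$ be finite $p$-subgroups with $A$ normal in $B$. Let $C$ be a bounded nonnegative complex of finite projectives with an augmentation $C\to\uZ$. Suppose the augmentation is a quasi-isomorphism at each $B'$ with $A\subsetneq B'\subseteq B$. Let $D$ be the mapping cone of $C(A)\to\Zp$, and suppose $D$ is concentrated in degrees at most $m$. Then $D^\vee$ is quasi-isomorphic over $B/A$ to a bounded complex of free $\Fp[B/A]$-modules in degrees at most $m$.
\end{lem}

\begin{proof}
Let $\Pi$ be the poset of subgroups $B'$ as in the statement. For a coefficient system $M$, form the complex $\beta M$ with
\[
(\beta M)_j=\bigoplus_{B_0\subsetneq\dots\subsetneq B_j}M(B_j),
\]
the sum being over chains in $\Pi$. It has a $B/A$-equivariant augmentation to $M(A)$. Write $M'\subseteq M(A)$ for the image and $\overline M$ for the cokernel.

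The same construction applies to $M(B')=\Zp[T^{B'}]$ for a finite $B$-set $T$. In that case $\beta M$ is a sum, over $t\in T^A$, of the chain complexes of the posets $\{B'\in\Pi:B'\mbox{ fixes }t\}$. Each of these posets is empty or has a largest element. Hence $\beta M$ is a resolution of $M'$, and $\overline M$ is the free abelian $\Zp$-module on the points of $T^A$ where $B/A$ acts freely.

Now pass to inverse limits, which are exact for compact modules, and to retracts. We find that for each finite projective $P$, the complex $\beta P$ resolves $P'$ and $\overline P$ is torsion free. Moreover $\overline P^{\,\vee}$ is a retract of a filtered colimit of free $\Fp[B/A]$-modules, so it is free.

By hypothesis $\beta C\to\beta\uZ$ is a quasi-isomorphism. So is $\beta\uZ\to\Zp$, since $\Pi$ has a largest element. Thus $C'\to\Zp$ is a quasi-isomorphism. Its cone is an acyclic subcomplex of $D$ with quotient $\overline C[1]$, and dualizing gives the result.
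\end{proof}

Define
\[
\lambda(\Gamma)=\max_A\bigl(\dim W_A+\log_p|A|\bigr),
\]
where $A$ runs over all finite $p$-subgroups, including the trivial one.

\begin{thm}\label{thm-alg}
{\bf The algebraic resolution.} There is an exact sequence of coefficient systems
\[
0\to C_L\to\dots\to C_0\to\uZ\to0
\]
with each $C_i$ a finite projective and $L\leq\lambda(\Gamma)$. If $\Gamma$ is pro-$p$, each $C_i$ can be taken to be a finite sum of the $P_A$.
\end{thm}

\begin{proof}
Put
\[
\lambda_A=\max_{A'\supseteq A}\bigl(\dim W_{A'}+\log_p[A':A]\bigr).
\]
Then $\dim W_A\leq\lambda_A\leq\lambda(\Gamma)$, and $\lambda_{A'}+1\leq\lambda_A$ when $A'\supsetneq A$.

List the conjugacy classes of finite $p$-subgroups so that their orders do not increase. We treat them in turn, starting from $C=0$. When we reach $A$, assume we have an augmented complex $C\to\uZ$ with two properties.
\begin{itemize}
\item It is a quasi-isomorphism at every subgroup already treated.
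\item Its terms are sums of projectives of types $A'$ already treated, and type $A'$ occurs only in degrees $0$ through $\lambda_{A'}$.
\end{itemize}

Let $\widetilde C$ be the cone of $C\to\uZ$, and let $D=\widetilde C(A)$. Only types that properly contain a conjugate of $A$ contribute to $C(A)$. Hence $D$ lies in degrees $0$ through $\lambda_A$.

A nontrivial finite $p$-subgroup of $W_A$ has the form $B/A$ with $B$ as in Lemma \ref{lem-sing}, and all subgroups larger than $A$ have been treated. So Lemmas \ref{lem-orbits} and \ref{lem-sing} verify the hypotheses of Proposition \ref{prop-perfect}. We obtain a quasi-isomorphism $Q\to D$, with $Q$ a complex of finitely generated projective $\Zp[[W_A]]$-modules in degrees $0$ through $\lambda_A$.

Its adjoint is a chain map $\Lambda_AQ\to\widetilde C$. Such a map amounts to a chain map $\Lambda_AQ[-1]\to C$ together with an extension of the augmentation over its cone $C^+$. We have $C^+_i=C_i\oplus\Lambda_AQ_i$, and the cone of $C^+\to\uZ$ is the cone of $\Lambda_AQ\to\widetilde C$. The latter is acyclic at $A$. It is still acyclic at the subgroups treated earlier, because $\Lambda_AQ$ vanishes there. This completes the inductive step.

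If $\Gamma$ is pro-$p$, then $\Zp[[W_A]]$ is local and each $Q_i$ is free.
\end{proof}

\section{Realizing the resolution by spectra}\label{sec-lift}

Let $S_p$ be the $p$-complete sphere. Let $\mathcal S$ be the $\infty$-category of compact objects in presheaves of $S_p$-modules on the category of finite continuous $\Gamma$-orbits. It is generated by the representable objects $S[\Gamma/U]$, with mapping spectra
\[
\Map(S[\Gamma/U],S[\Gamma/U'])=S_p\wedge(\Gamma/U')^U_+.
\]
We write $\mathbf 1$ for $S[\Gamma/\Gamma]$. For a finite $p$-subgroup $A$ define
\[
S[[\Gamma/A]]=\{S[\Gamma/AU]\}_U\in\operatorname{Pro}(\mathcal S),
\]
where $U$ runs over the open normal subgroups.

Let $\Sigma_\Gamma$ be the sum of the $S[[\Gamma/A]]$ over a set of representatives for the conjugacy classes. Let $R$ be its endomorphism $S_p$-algebra, and let $M$ be the $R$-module $\Map(\Sigma_\Gamma,\mathbf 1)$.

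\begin{lem}\label{lem-ring}
{\bf The endomorphism ring is connective.} Both $R$ and $M$ are connective. Modules over $\pi_0R$ are coefficient systems, and $M\otimes_R\pi_0R\simeq\uZ$.
\end{lem}

\begin{proof}
By the definition of maps of pro-objects,
\[
\Map(S[[\Gamma/A]],S[[\Gamma/A']])=\lim_{U'}\;S_p\wedge(\Gamma/A'U')^A_+.
\]
The homotopy groups of the terms are compact, so there is no $\lim^1$. The limit of the finite sets $(\Gamma/A'U')^A$ is $(\Gamma/A')^A$. Thus the mapping spectrum is connective, with $\pi_0=\mathcal O(A,A')$. This identifies $\pi_0R$-modules with coefficient systems.

The $S_p$-module $H\Zp$ is connective with finitely many cells in each dimension. Tensoring with it therefore commutes with this limit of connective modules, and so $R\otimes_{S_p}H\Zp\simeq\pi_0R$.

Finally $\Map(S[[\Gamma/A]],\mathbf 1)=S_p$ for each $A$. Hence $M$ is connective and
\[
M\otimes_R\pi_0R\simeq M\otimes_{S_p}H\Zp\simeq\uZ.\qedhere
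\]
\end{proof}

\begin{thm}\label{thm-cells}
{\bf Lifting to pro-spectra.} Let $C\to\uZ$ be a resolution of length $L$ by finite projectives. There are maps
\[
0=X_{-1}\to X_0\to\dots\to X_L\to\mathbf 1
\]
in $\operatorname{Pro}(\mathcal S)$ with $X_i/X_{i-1}\simeq\Sigma^i\widehat C_i$. Here $\widehat C_i$ is a retract of a finite sum of objects $S[[\Gamma/A]]$, and $\pi_0\Map(\Sigma_\Gamma,\widehat C_i)=C_i$. The boundary maps induce the differentials of $C$, and $X_0\to\mathbf 1$ induces its augmentation.
\end{thm}

\begin{proof}
For a connective ring spectrum $R$, the functor $\pi_0$ is an equivalence from the homotopy category of finitely generated projective $R$-modules to that of finitely generated projective $\pi_0R$-modules. Homotopy classes of maps from such a module $P$ to any module $N$ are given by $\Hom(\pi_0P,\pi_0N)$; see \cite[\S7.2.2]{HA}. Let $P_i$ be the lift of $C_i$.

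Put $N_0=M$. Suppose $N_i$ is connective and $N_i\otimes_R\pi_0R$ is discrete, equal to the image of $C_i$ in the previous term of the augmented complex. By Lemma \ref{lem-ring} this holds for $i=0$. That image is then $\pi_0N_i$, so the surjection from $C_i$ onto it lifts to a map $P_i\to N_i$.

Let $N_{i+1}$ be the fiber. It is connective since the map is onto on $\pi_0$. Its base change to $\pi_0R$ is the kernel of the surjection, which by exactness is the image of $C_{i+1}$. Thus the induction continues.

At the end $N_{L+1}$ is connective with trivial base change, so it is zero. Let $M_i$ be the fiber of the composite of connecting maps $M\to\Sigma^{i+1}N_{i+1}$. Then $M_L=M$ and $M_i/M_{i-1}\simeq\Sigma^iP_i$, with the required boundary maps.

The functor $\Map(\Sigma_\Gamma,-)$ is an equivalence from the thick subcategory generated by $\Sigma_\Gamma$ to perfect $R$-modules. For $X$ in that subcategory, maps $X\to\mathbf 1$ are the same as $R$-module maps $\Map(\Sigma_\Gamma,X)\to M$. Take $X_i$ to correspond to $M_i$.
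\end{proof}

Now we bring in $E$.

\begin{thm}\label{thm-quot}
{\bf The topological resolution.} Let $G\subseteq\GG$ be closed, and let $Z$ be a finite normal $p$-subgroup of $G$. Then $E^{hG}$ has a resolution of length at most $\lambda(G/Z)$. Its terms are retracts of finite wedges of spectra $E^{hF}$, for finite $p$-subgroups $F\subseteq G$ containing $Z$.
\end{thm}

\begin{proof}
Put $\Gamma=G/Z$. Send a finite $\Gamma$-orbit $T$ to the value of the Devinatz--Hopkins functor on $\GG\times_GT$. The $K(n)$-local category is stable, idempotent complete and $S_p$-linear, so this extends to an exact $S_p$-linear contravariant functor on $\mathcal S$. Taking $K(n)$-local filtered colimits extends it further to an exact contravariant functor $\mathbf E$ on $\operatorname{Pro}(\mathcal S)$. We have
\[
\mathbf E(\mathbf 1)=E^{hG}\qquad\mbox{and}\qquad\mathbf E(S[[\Gamma/A]])=E^{hF},
\]
where $F$ is the preimage of $A$ in $G$.

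Apply Theorem \ref{thm-cells} to the complex of Theorem \ref{thm-alg}, and put $Y_i=\mathbf E(X_i)$ and $I_i=\mathbf E(\widehat C_i)$. This gives a tower of the required shape and a map $E^{hG}\to Y_L$.

Let $J=\Map^c(\GG,K_*)$, with $G$ acting by right translation, and let $C_i(1)$ denote the value of $C_i$ at the trivial subgroup. We claim that
\[
K_*I_i\cong\Hom^c_G(C_i(1),J),
\]
compatibly with the differentials and the augmentation. For the objects $S[[\Gamma/A]]$ and $\mathbf 1$ the isomorphism is (\ref{eq-K}). To check naturality, consider a map $S[[\Gamma/A]]\to S[[\Gamma/A']]$ followed by projection to a finite stage $S[\Gamma/A'U']$. It factors through some $S[\Gamma/AU]$, where it is homotopic to a $\Zp$-linear combination of maps of orbits. The isomorphism (\ref{eq-K}) is natural for these, and $K_*$ commutes with the colimits involved. Maps to $\mathbf 1$ are treated in the same way. The claim follows by passing to retracts.

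As a right $G$-space, $\GG$ is homeomorphic to $(\GG/G)\times G$. Hence
\[
\Hom^c_G(P,J)\cong P^\vee\otimes\Map^c(\GG/G,K_*)
\]
naturally in the compact module $P$. The augmented complex $C(1)\to\Zp$ is exact and torsion free, so
\[
0\to K_*E^{hG}\to K_*I_0\to\dots\to K_*I_L\to0
\]
is exact. The spectral sequence of the finite tower now shows that $E^{hG}\to Y_L$ is a $K_*$-isomorphism. It is therefore an equivalence of $K(n)$-local spectra.
\end{proof}

Taking $Z$ trivial proves Theorem \ref{thm-res}(ii). The assertion there about pro-$p$ groups follows from the last sentence of Theorem \ref{thm-alg}.

\section{The length of the resolution}\label{sec-length}

Let $Z=\{\pm1\}\subset\GG$ if $p=2$, and let $Z$ be trivial otherwise.

\begin{lem}\label{lem-upper}
{\bf The upper bound.} $\lambda(\GG/Z)=n^2$.
\end{lem}

\begin{proof}
The trivial subgroup contributes $n^2$. Let $A$ be a nontrivial finite $p$-subgroup with preimage $F\subset\GG$. The center of $\GG$ is $\Zp^\times$, whose $p$-power torsion is $Z$. So $F$ contains a noncentral element, and in particular $n\geq2$. A lift of this element to $\mathbb D^\times$ generates a field of degree at least 2 over $\mathbf Q_p$, whose centralizer has dimension at most $n^2/2$. Thus $\dim W_A\leq n^2/2$.

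Let $p^v$ be the largest power of $p$ dividing $n$. A finite $p$-subgroup of a division algebra is cyclic or generalized quaternion. If $\mathbb D$ contains an element of order $p^a$ with $a\geq 1$, then $(p-1)p^{a-1}$ divides $n$. Hence $|F\cap\mathbb S|$ is at most $p^{v+1}$ for odd $p$, and at most $2^{v+2}$ for $p=2$. The image of $F$ in the Galois group has order at most $p^v$. In both cases we get
\[
\log_p|A|\leq2v+1.
\]
This is at most $n^2/2$ unless $p=n=2$.

When $p=n=2$ the only case left is $|A|=8$. Then $F\cap\mathbb S$ has order 8 and no element of order 8, so it is the quaternion group. It spans $\mathbb D$, so $\dim W_A=1$, and $1+3=n^2$.
\end{proof}

\begin{lem}\label{lem-lower}
{\bf The lower bound.} Every resolution of $L_{K(n)}S^0$ has length at least $n^2$.
\end{lem}

\begin{proof}
The spectra in a resolution have pro-free Morava modules, and their $K$-homology is the reduction of these modulo $\mathfrak m$. So the sequence of Definition \ref{def-res} is one of discrete $\GG$-modules.

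Let $U\subset\mathbb S$ be an open torsion free pro-$p$ subgroup. It acts freely on $\GG/F$ for finite $F$, so (\ref{eq-K}) shows that each $K_0I_i$ has no higher $U$-cohomology. A resolution of length $L$ therefore forces $H^j(U;\mathbf F_{p^n})=0$ for $j>L$. This group is nonzero for $j=n^2$.
\end{proof}

Theorem \ref{thm-res}(i) follows from Theorem \ref{thm-quot} and these two lemmas. For $n=1$ and $p=2$ we have $\GG/Z\cong\mathbf Z_2$, and the construction returns the classical fiber sequence involving $KO$.

\section{The Hurewicz image of norms}\label{sec-det}

In this section $H=H\Fp$, homology has coefficients in $\Fp$, and $\mathcal A$ is the dual Steenrod algebra with positive degree part $\overline{\mathcal A}$. Group actions on spectra are Borel actions.

For a connective spectrum $Y$ define
\[
P_tY=\operatorname{Tot}\bigl(\tau_{\leq t}(H^{\wedge\bullet+1}\wedge Y)\bigr).
\]
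The tower $\{P_tY\}$ gives the Adams spectral sequence from its $E_2$-term on, indexed by internal degree. In particular a nonzero element of $\pi_iS^0_{(p)}$ has Adams filtration $s$ iff its image in $\pi_iP_tS^0$ is first nonzero for $t=i+s$.

\begin{lem}\label{lem-P}
{\bf Properties of $P_t$.}
\begin{enumerate}
\item[(i)] $P_tY$ has a natural finite filtration with $(t+1)(t+2)/2$ layers. They are the Eilenberg--Mac~Lane spectra $\Sigma^{i-s}(\overline{\mathcal A}^{\otimes s}\otimes H_*Y)_i$ for $0\leq s\leq i\leq t$.
\item[(ii)] $P_t$ preserves cofiber sequences that are short exact in homology.
\item[(iii)] If $Y$ is an $H$-module, the natural map $\tau_{\leq t}Y\to P_tY$ is an equivalence.
\item[(iv)] $\pi_iS^0_{(p)}\to\pi_iP_{2k}S^0$ is an isomorphism for $0<i\leq k$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), filter first by Postnikov degree $i$ and then by cosimplicial degree $s$. The normalized cochains are the groups displayed, and they vanish for $s>i$.

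For (ii), such a sequence is short exact on the homotopy groups of each cosimplicial term, so it survives truncation. For (iii), the augmented cosimplicial spectrum is split, and it remains so after truncation.

For (iv), the fiber of $S_p\to P_{2k}S^0$ has a complete filtration built from the groups $\Ext_{\mathcal A}^{s,t}(\Fp,\Fp)$ with $t>2k$, placed in stem $t-s$. These vanish for $0<t-s<s$ \cite{Adams,Liu}. Hence the fiber has no homotopy in dimensions $1$ through $k$. Its $\pi_0$ comes from the tower detecting the powers of $p$, and injects into $\pi_0S_p$.
\end{proof}

For an elementary abelian $p$-group $V$, let $C_V$ be the cofiber of the unit $S^0\to H^{\wedge V}$. Suppose that $V=A\times V'$. Multiplying together the factors in each coset of $A$ gives a $V$-equivariant map $H^{\wedge V}\to H^{\wedge V'}$ under $S^0$, where $A$ acts trivially on the target. It induces a map $\mu:C_V\to C_{V'}$.

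\begin{lem}\label{lem-ghost}
{\bf One direct factor kills the layers.} If $|A|>t$ and $j\leq t$, then the composite
\[
H^*(V;H_jC_V)\xrightarrow{\ \mu_*\ }H^*(V;H_jC_{V'})\xrightarrow{\ \operatorname{res}\ }H^*(V';H_jC_{V'})
\]
is zero.
\end{lem}

\begin{proof}
We may assume $j>0$, so that $H_jC_V=(\mathcal A^{\otimes V})_j$. Choose a homogeneous basis of $\mathcal A$ containing 1. Then $H_jC_V$ has a basis of tensor monomials, which $V$ permutes up to sign.

The {\em support} of a monomial is the set of positions where its entry is not 1. It is nonempty and has at most $j$ elements. The stabilizer $B$ of the line spanned by the monomial acts freely on the support, so $|B|\leq t$. Being a $p$-group, $B$ acts trivially on that line. Thus $H_jC_V$ is a sum of modules induced from subgroups $B$ of order at most $t$.

By Shapiro's lemma, $H^*(V;H_jC_V)$ is spanned by transfers from such subgroups. The same is then true of its image under $\mu_*$. For $y\in H^*(B;H_jC_{V'})$ the double coset formula reads
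\[
\operatorname{res}^V_{V'}\operatorname{tr}_B^Vy=\sum_{g\in V/BV'}g\cdot\operatorname{tr}_{B\cap V'}^{V'}\operatorname{res}^B_{B\cap V'}y.
\]
The representatives $g$ can be chosen in $A$. This subgroup is central and acts trivially on the coefficients, so all the terms are equal. Their number is a power of $p$ that is at least $|A|/|B|>1$. The sum is therefore zero.
\end{proof}

\begin{thm}\label{thm-retract}
{\bf Splitting off the truncated Adams tower.} If $V$ has rank at least $r(p,k)$ and $0\leq t\leq2k$, then the natural map
\[
P_tS^0\to(P_tH^{\wedge V})^{hV}\simeq(\tau_{\leq t}H^{\wedge V})^{hV}
\]
has a left inverse.
\end{thm}

\begin{proof}
The equivalence is Lemma \ref{lem-P}(iii). Put $\ell=(k+1)(2k+1)$, and let $A$ have rank $1+\lfloor\log_p2k\rfloor$, so that $|A|>2k$. By first multiplying along a complementary direct factor and restricting, we may assume that $V=A^\ell$.

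Write $V_j=A^j$ and $T_j=(P_tC_{V_j})^{hV_j}$. The map $\mu$ followed by restriction gives maps
\[
T_\ell\to T_{\ell-1}\to\dots\to T_0.
\]
By Lemma \ref{lem-P}(i) these are maps of filtered spectra with at most $\ell$ layers.

Each layer of $T_j$ is a suspension of the homotopy fixed points of an Eilenberg--Mac~Lane spectrum on a sum of modules $H_iC_{V_j}$ with $i\leq t$. The induced maps of layers are $H$-linear, and by Lemma \ref{lem-ghost} they vanish on homotopy groups. So they are null.

It follows that a map into some filtration stage of $T_j$ lifts to the next stage after composition with $T_j\to T_{j-1}$. Starting with the identity of $T_\ell$ and doing this $\ell$ times, we see that $T_\ell\to T_0$ is null.

By Lemma \ref{lem-P}(ii) there is a cofiber sequence
\[
\Sigma^{-1}T_\ell\xrightarrow{\ \partial\ }(P_tS^0)^{hV}\to(P_tH^{\wedge V})^{hV}.
\]
Our maps are all compatible with the unit. Hence the composite of $\partial$ with the restriction $(P_tS^0)^{hV}\to P_tS^0$ factors through $\Sigma^{-1}T_\ell\to\Sigma^{-1}T_0$, and is null. The restriction therefore extends over $(P_tH^{\wedge V})^{hV}$. Since $V$ acts trivially on $P_tS^0$, this extension is the desired left inverse.
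\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-det}]
For (i), take $t=2k$ in Theorem \ref{thm-retract}. The composite
\[
\pi_i(H^{\wedge V})^{hV}\to\pi_i(\tau_{\leq2k}H^{\wedge V})^{hV}\to\pi_iP_{2k}S^0\cong\pi_iS^0_{(p)}
\]
is a left inverse to the Hurewicz map, the isomorphism being Lemma \ref{lem-P}(iv).

The homotopy fixed point spectral sequence is that of the tower $\{(\tau_{\leq t}H^{\wedge V})^{hV}\}$. For each $t\leq2k$, Theorem \ref{thm-retract} shows that an element of $\pi_iS^0_{(p)}$ vanishes at stage $t$ of this tower iff it vanishes in $P_tS^0$. A nonzero element with $0<i\leq k$ is nonzero at stage $2k$. Hence the two filtrations agree.

For (ii), choose an elementary abelian subgroup $V\subset G$ of rank $r(2,k)$ that does not contain $C_2$. It acts freely on $G/C_2$. By the double coset formula for the norm, the restriction of $MU^{((G))}$ to $V$ is a smash product of copies of $N_e^VMU$. Multiplying these together and applying the Thom class $MU\to H$ gives a unital $V$-map to $H^{\wedge V}$. So the Hurewicz map of (i) factors through $\pi_i^GMU^{((G))}_{(2)}$, and its left inverse provides the one we need.
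\end{proof}

\end{document}
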